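# Small specializations in partially degenerate families of abelian varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zhang's conjecture on small specializations for every non-isotrivial simple abelian scheme over a curve whose fibres have, at one finite place, bad but not totally degenerate reduction. Outside a finite set of parameters, the specialized Néron–Tate form is bounded below by a fixed multiple of the generic one on the whole Mordell–Weil group. In particular, the Néron–Tate class of every non-torsion section lies in the positive cone. The hypothesis is stable under base change, and it holds for a positive proportion of the pencils of plane curves of each degree at least five.

## 0. Introduction

In [Mo], Moriwaki showed that a Hermitian sheaf on an arithmetic surface which violates Bogomolov's inequality yields an element of the positive cone, that is, an arithmetic divisor class with positive degree and positive self-intersection. For a nef class of positive degree, membership in this cone is a Diophantine statement. By the theorem on successive minima [Zh2], it means that only finitely many points have sufficiently small height. The Arakelov dualizing sheaf of a stable curve was shown to lie in the cone first in the presence of a singular fibre [Zh1], and later in general [Ul]. In this paper we take a similar first step for the Néron–Tate classes of sections of an abelian scheme.

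Let $K$ be a number field and $S$ a smooth geometrically connected curve over $K$. Let $\pi:\mathcal A\to S$ be an abelian scheme of relative dimension $g$ with generic fibre $A$, and $L$ a symmetric, rigidified, relatively ample line bundle on $\mathcal A$. For $P\in A(\overline K(S))$ and $s\in S(\overline K)$, we write $\hat h_s(P)$ for the Néron–Tate height of $P(s)$, and $\hat h_\eta(P)$ for the Néron–Tate height of $P$ over the function field. The function $s\mapsto \hat h_s(P)$ is the height of a nef adelic line bundle $\overline L_P$ of degree $\hat h_\eta(P)$ on $S$ (see §1.1). We also fix a Weil height $h\ge 0$ attached to a divisor of degree one on the completion of $S_{\overline K}$.

For a finitely generated torsion free subgroup $\Lambda\subset A(\overline K(S))$, let $\operatorname{Reg}_s(\Lambda)$ be the discriminant of the quadratic form $\hat h_s$ on $\Lambda$. Zhang conjectured in [Zh3, §4] that, if $A$ is non-isotrivial and geometrically simple and $g\ge2$, then there is $\varepsilon>0$ with $\operatorname{Reg}_s(\Lambda)\ge\varepsilon$ for all but finitely many $s\in S(\overline K)$.

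Let $v$ be a finite place of $K$. We say that $\mathcal A$ is *partially degenerate at $v$* if, for every $s\in S(\overline K_v)$, the semi-abelian reduction of $\mathcal A_s$ is neither an abelian variety nor a torus. This forces $g\ge 2$. The property is preserved by finite extensions of $K$ and by pull-back to other curves. Our main result is the following.

**Theorem A.** *Assume that $A$ is non-isotrivial and geometrically simple, and that $\mathcal A$ is partially degenerate at some finite place. Then there are a constant $c>0$ and a finite set $\Sigma\subset S(\overline K)$ such that*
$$\hat h_s(P)\ \ge\ c\,(1+h(s))\,\hat h_\eta(P)$$
*for all $s\in S(\overline K)\setminus\Sigma$ and all $P\in A(\overline K(S))$.*

**Corollary B.** *Under the assumptions of Theorem A, Zhang's conjecture holds for every $\Lambda$. Moreover, $\widehat{\deg}(\overline L_P^{\,2})\ge c\,\hat h_\eta(P)^2$ for every $P\in\mathcal A(S)$. Thus $\overline L_P$ lies in the positive cone unless $P$ is torsion.*

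Without simplicity, we obtain the relative Bogomolov conjecture of [DGH] for sections, and hence, by base change, for all curves in $\mathcal A$ dominating $S$.

**Theorem C.** *Assume that $\mathcal A$ is partially degenerate at some finite place. If $P\in A(\overline K(S))$ and $\mathbb ZP$ is Zariski dense in $A$, then $\{s\in S(\overline K)\mid \hat h_s(P)<\varepsilon\}$ is finite for some $\varepsilon>0$.*

Partial degeneration can be imposed by congruences. Put $E=(x^2+y^2)z^2+x^2y^2-z^4$.

**Corollary D.** *Let $d\ge5$, and let $F,G\in\mathbb Z[x,y,z]$ be forms of degree $d$ which span a Lefschetz pencil over $\mathbb Q$ and satisfy*
$$F\equiv x^{d-4}E,\qquad G\equiv y^{d-4}E\pmod 3 .$$
*Then the conclusions of Theorem A and Corollary B hold for the Jacobians of the smooth members of the pencil, after any non-constant base change to a curve over a number field. These pairs form a positive proportion of all pairs of integral forms of degree $d$.*

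The earlier results in the literature known to us are of two kinds. Lower bounds for heights were obtained for products of elliptic curves by DeMarco and Mavraki [DM1], [DM2] and by Kühne [Ku]. For general families, the parameters of height exactly zero were treated by Masser and Zannier [MZ], Barroero and Capuano [BC], and Gao and Habegger [GH].

Our proof does not use vector bundles. If small parameters exist, their specializations generate a Zariski dense supply of small points in the total space $\mathcal A$, and these must be distributed like their translates by torsion points. On the other hand, a point of a non-archimedean curve cannot contribute both a new direction to the value group and a transcendental element to the residue field. Hence, in a partially degenerate fibre, a finitely generated group stays away from one of its torsion translates.

Several ingredients are due to others. The variational argument is that of [SUZ], [Yu] and [YZ], and the comparison of two small sequences goes back to [Ul]. Sections with real coefficients were used in [DM2]. Degenerate places were exploited for the Bogomolov conjecture over function fields by Gubler [Gu1] and Yamaki [Ya].

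We do not prove Zhang's conjecture in general. Theorem 3.2 below needs no hypothesis on the reduction, but it does not exclude small parameters which accumulate only at fibres with good or totally degenerate reduction. The constants we obtain are not effective.

In §1 we collect what we need about heights, analytic spaces and uniformization. §2 contains the local statement on finitely generated groups. In §3 we restrict the distribution of small parameters, and in §4 we deduce the results stated above.

## 1. Preliminaries

Removing finitely many points, we assume that $S$ is affine. Then $\mathcal A$ is a quasi-projective variety of dimension $n=g+1$. We fix a finitely generated subgroup $\Gamma\subset\mathcal A(S)$, a norm $\|\cdot\|$ on $\Gamma_{\mathbb R}=\Gamma\otimes\mathbb R$, and a finite place $v$ of residue characteristic $p$. Heights are normalized relative to $K$.

### 1.1. Heights and adelic line bundles

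We denote by $\hat h$ the fibrewise Néron–Tate height on $\mathcal A(\overline K)$. The functions $\hat h_s$ and $\hat h_\eta$ extend to positive semidefinite quadratic forms on $\Gamma_{\mathbb R}$. By Silverman's theorems [Si], applied to generators of $\Gamma$ and their sums, there is a constant $c_0$ with
$$\hat h_s(P)\le c_0(1+h(s))\|P\|^2\qquad(s\in S(\overline K),\ P\in\Gamma_{\mathbb R}),\tag{1.1.1}$$
and, in the space of quadratic forms on $\Gamma_{\mathbb R}$,
$$\hat h_s/h(s)\longrightarrow\hat h_\eta\qquad\text{as } h(s)\to\infty.\tag{1.1.2}$$

We use the adelic $\mathbb Q$-line bundles on quasi-projective varieties of Yuan and Zhang [YZ], written additively. Nef ones are stable under sums and pull-backs, and they have non-negative heights and intersection numbers. The geometric part of $\overline M$ is denoted by $\widetilde M$.

For real $t\ge0$, let $t\overline N$ be the trivial bundle with a constant archimedean metric, chosen so that its height function is $t$. It is nef, and $\overline M^{\,n}\cdot\overline N=\widetilde M^{\,n}$ on $\mathcal A$.

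The arithmetic bigness theorem [YZ, Theorem 5.2.2] gives the following.

**Theorem 1.1.3.** *Let $\overline M_1,\overline M_2$ be nef adelic $\mathbb Q$-line bundles on $\mathcal A$ with*
$$\overline M_1^{\,n+1}>(n+1)\,\overline M_1^{\,n}\cdot\overline M_2 .$$
*Then a positive multiple of $\overline M_1-\overline M_2$ has a non-zero effective section. In particular, $h_{\overline M_1}\ge h_{\overline M_2}$ outside a proper Zariski closed subset.*

By [YZ, §6.1], Tate's limit process extends $L$ to a nef adelic $\mathbb Q$-line bundle $\overline L$ with $[2]^*\overline L=4\overline L$ and $h_{\overline L}=\hat h$. For $Q\in\Gamma$ we put $\overline L_Q=Q^*\overline L$. Its geometric degree is $\hat h_\eta(Q)$, since both numbers are given by the same Tate limit.

**Lemma 1.1.4.** *The map $Q\mapsto\overline L_Q$ extends to a quadratic map on $\Gamma_{\mathbb Q}$ with nef values. For $Q\in\Gamma_{\mathbb Q}$, the bundle $\overline M_Q=\overline L+\pi^*\overline L_Q$ is nef, and*
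$$h_{\overline M_Q}(x)=\hat h(x)+\hat h_{\pi(x)}(Q),\qquad \widetilde M_Q^{\,n}\ \ge\ n\,\deg_L(A)\,\hat h_\eta(Q).$$

*Proof.* Consider on $\mathcal A\times_S\mathcal A$ the bundle
$$(p_1+p_2)^*\overline L+(p_1-p_2)^*\overline L-2p_1^*\overline L-2p_2^*\overline L .$$
Its underlying rigidified line bundle is trivial. So its metric is given by a continuous function $\varphi$ with $\varphi\circ[2]=4\varphi$. As $\varphi$ is bounded on each analytic fibre over $S$, it vanishes.

Thus $Q\mapsto\overline L_Q$ satisfies the parallelogram law, and we may set $\overline L_{Q/k}=k^{-2}\overline L_Q$. The formula for the height is clear. Finally, every term in the binomial expansion of $\widetilde M_Q^{\,n}$ is non-negative, and one of them is
$$n\,\widetilde L^{\,g}\cdot\pi^*\widetilde L_Q=n\deg_L(A)\,\hat h_\eta(Q).\qquad\square$$

### 1.2. Analytic spaces

For a variety $X$ over $K$, let $X^{\mathrm{an}}$ be the Berkovich space of $X_{K_v}$ [Be]. It is locally compact and, as $K$ is countable and dense in $K_v$, second countable. Hence the space $C_c(X^{\mathrm{an}})$ of continuous real functions with compact support is separable for the supremum norm.

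For $x\in X(\overline K)$, let $\delta_x$ be the probability measure on $X^{\mathrm{an}}$ obtained by averaging over the $K$-embeddings of $K(x)$ into $\overline K_v$.

A *model function* on a projective variety $X$ is the function on $X^{\mathrm{an}}$ defined by a $\mathbb Q$-Cartier divisor supported over $v$ on a projective $O_K$-model. Model functions are dense in $C(X^{\mathrm{an}})$ by a theorem of Gubler (see [Yu, §3]). Every Hermitian line bundle is a difference of nef ones. So, with the absolute value at $v$ suitably normalized, each model function $f$ satisfies
$$\int f\,d\delta_x=h_{\overline D_1}(x)-h_{\overline D_2}(x)\qquad (x\in X(\overline K))\tag{1.2.1}$$
for some nef $\overline D_1,\overline D_2$.

Every point of $\mathcal A^{\mathrm{an}}$ is the image of some $x\in\mathcal A(C)$, where $C$ is a complete algebraically closed valued extension of $K_v$. We use the same letter for $x$ and its image. For $f\in C_c(\mathcal A^{\mathrm{an}})$ and $m\ge1$, put
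$$T_mf(x)=m^{-2g}\sum_{\xi\in\mathcal A_{\pi(x)}(C)[m]}f(x+\xi).$$
This depends only on the image of $x$, since two representatives become equal over a common extension.

**Lemma 1.2.2.** *We have $T_mf\in C_c(\mathcal A^{\mathrm{an}})$. For $x\in\mathcal A(\overline K)$,*
$$\int T_mf\,d\delta_x=m^{-2g}\sum_{\xi\in\mathcal A_{\pi(x)}(\overline K)[m]}\int f\,d\delta_{x+\xi}.$$

*Proof.* Let $S'\to S$ be a finite étale cover which trivializes $\mathcal A[m]$. The pull-back of $T_mf$ to $\mathcal A_{S'}^{\mathrm{an}}$ is a finite sum of continuous functions. The map $\mathcal A_{S'}^{\mathrm{an}}\to\mathcal A^{\mathrm{an}}$ is proper and surjective, so $T_mf$ is continuous. Its support lies over the compact set $\pi(\operatorname{supp}f)$. The formula holds because conjugation carries the $m$-torsion of a fibre onto the $m$-torsion of the conjugate fibre. $\square$

**Lemma 1.2.3.** *If $s_j\in S(\overline K)$ and $h(s_j)$ is bounded, then a subsequence of $(\delta_{s_j})$ converges weakly to a probability measure on $S^{\mathrm{an}}$.*

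*Proof.* Embed $S$ as a closed curve in an affine space with coordinates $t_i$. The function $\rho=\log\max(1,|t_i|)$ is non-negative and proper on $S^{\mathrm{an}}$. The integral $\int\rho\,d\delta_{s_j}$ is at most the naive height of $s_j$, so it is bounded. Therefore the sequence is tight. $\square$

### 1.3. Toric rank

Let $X$ be an abelian variety of dimension $g$ over a complete algebraically closed valued extension $C$ of $K_v$. We recall Raynaud's uniformization ([BL, §1], [Gu2, §4]). There is an extension
$$1\longrightarrow\mathbb G_m^r\longrightarrow \widetilde X\overset{q}{\longrightarrow}B\longrightarrow0,$$
where $B$ is an abelian variety with good reduction $\overline B$. There is also a subgroup $M\simeq\mathbb Z^r$ of $\widetilde X(C)$ with $X^{\mathrm{an}}=\widetilde X^{\mathrm{an}}/M$.

The logarithms of the absolute values of the torus coordinates define a continuous map $\operatorname{val}:\widetilde X^{\mathrm{an}}\to\mathbb R^r$. It restricts to a homomorphism $\widetilde X(C)\to(\log|C^\times|)^r$, and it maps $M$ isomorphically onto a lattice of $\mathbb R^r$.

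The number $r$ is the *toric rank* of $X$. It is the dimension of the toric part of the semi-abelian reduction. For $s\in S^{\mathrm{an}}$, with completed residue field $\mathcal H(s)$, let $r(s)$ be the toric rank of $\mathcal A_s$ over the completed algebraic closure of $\mathcal H(s)$.

**Lemma 1.3.1.** *If $\mathcal A$ is partially degenerate at $v$, then $0<r(s)<g$ for all $s\in S^{\mathrm{an}}$.*

*Proof.* Let $\mathcal S$ be a projective model of the completion of $S$ over the valuation ring of $K_v$. By Gabber's lemma [De2], there is a proper surjection $\mathcal S'\to\mathcal S$ such that the pull-back of $\mathcal A$ extends to a semi-abelian scheme $\mathcal G$ over $\mathcal S'$. We may assume that $\mathcal S'$ is integral, and so flat over the valuation ring.

Lift $s$ to $\mathcal S'$, and let $y$ be its specialization. Then $r(s)$ is the toric rank of $\mathcal G_y$. The toric rank is a constructible function, so it takes the same value at some closed point $y_0$ of the special fibre. Since $\mathcal S'$ is integral and flat, $y_0$ is the specialization of a $\overline K_v$-point lying over $S$. The hypothesis applies to this point. $\square$

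## 2. Finitely generated subgroups of degenerate abelian varieties

In this section we show that a finitely generated group cannot be spread out in a partially degenerate fibre. This is where the hypothesis on the reduction enters.

**Theorem 2.1.** *Let $X$, $C$ and $r$ be as in §1.3. Let $\Delta\subset X(C)$ be a finitely generated subgroup, and $Z$ its closure in $X^{\mathrm{an}}$. Assume one of the following.*

(2.1.1) *$r>0$, and the $\mathbb Q$-vector space $\log|C^\times|$ has dimension one.*

(2.1.2) *$r<g$, and the residue field of $C$ is algebraic over $\mathbb F_p$.*

*Then there is a torsion point $\xi\in X(C)$ with $Z\cap(Z+\xi)=\emptyset$.*

*Proof.* Since $Z+\xi$ is the closure of $\Delta+\xi$, it suffices to place $\Delta$ and $\Delta+\xi$ in disjoint closed sets.

First assume (2.1.1). The map $\operatorname{val}$ induces a continuous map
$$\tau:X^{\mathrm{an}}\longrightarrow\mathbb R^r/\operatorname{val}(M),$$
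which is a homomorphism on $X(C)$. The space $(\log|C^\times|)^r$ has dimension $r$ over $\mathbb Q$, so it equals $\operatorname{val}(M)\otimes\mathbb Q$. Hence $\tau(X(C))$ is a torsion group, and $\tau(\Delta)$ is finite.

The group $\widetilde X(C)$ is divisible. Dividing elements of $M$, we see that every torsion point of $\mathbb R^r/\operatorname{val}(M)$ is the image of a torsion point of $X(C)$. As $r>0$, we can choose a torsion point $\xi$ with $\tau(\xi)\notin\tau(\Delta)$. The inverse images under $\tau$ of the finite sets $\tau(\Delta)$ and $\tau(\Delta)+\tau(\xi)$ are the required closed sets.

Next assume (2.1.2). The inverse image $\widetilde\Delta$ of $\Delta$ in $\widetilde X(C)$ is finitely generated and contains $M$. Put $\Delta_B=q(\widetilde\Delta)$. Every point of $\overline B$ over $\overline{\mathbb F}_p$ is torsion, so the reduction $\overline\Delta_B$ of $\Delta_B$ is finite. The kernel $\Delta_0$ of $\Delta_B\to\overline\Delta_B$ is finitely generated.

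Coordinates on the formal group of $B$ identify the residue class of the origin in $B^{\mathrm{an}}$ with the open unit polydisc. The formal group law has integral coefficients. So, for $0<\rho<1$, the $C$-points of the closed polydisc $D_\rho$ of radius $\rho$ form a subgroup, and translation by them preserves $D_\rho$. Choose $\rho<1$ such that $D_\rho$ contains a finite set of generators of $\Delta_0$, and put
$$W=\bigcup_{b\in\Delta_B}(b+D_\rho).$$
This is a finite union of compact sets. It is stable under $\Delta_B$, and all its points reduce into $\overline\Delta_B$.

Since $\dim B>0$, there is a torsion point of $B(C)$, of order prime to $p$, whose reduction is not in $\overline\Delta_B$. As $\mathbb G_m^r(C)$ is divisible, it lifts to a torsion point $\widetilde\xi\in\widetilde X(C)$. The sets $q^{-1}(W)$ and $q^{-1}(W)+\widetilde\xi$ are closed and stable under $M$. They are disjoint because their images in $\overline B$ are disjoint. Their images in $X^{\mathrm{an}}=\widetilde X^{\mathrm{an}}/M$ are therefore disjoint closed sets. These contain $\Delta$ and $\Delta+\xi$ respectively, where $\xi$ is the image of $\widetilde\xi$. $\square$

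**Corollary 2.2.** *Let $s\in S^{\mathrm{an}}$ satisfy $0<r(s)<g$. Then there are $m\ge1$ and $f\in C_c(\mathcal A^{\mathrm{an}})$ such that*
$$(T_mf-f)(R(s))\ge2\qquad\text{for all }R\in\Gamma.$$

*Proof.* Let $H=\mathcal H(s)$, let $\widetilde H$ be its residue field, and let $C$ be its completed algebraic closure. Since $S$ is a curve, Abhyankar's inequality gives
$$\dim_{\mathbb Q}\bigl((|H^\times|/|K_v^\times|)\otimes\mathbb Q\bigr)+\operatorname{trdeg}(\widetilde H/\mathbb F_p)\le1 .$$
One of the two terms vanishes. Hence $X=\mathcal A_s\otimes_HC$ satisfies (2.1.1) or (2.1.2).

Apply Theorem 2.1 to $\Delta=\{R(s)\mid R\in\Gamma\}$, and let $m$ be the order of $\xi$. The fibre of $\mathcal A^{\mathrm{an}}$ over $s$ is the quotient of $X^{\mathrm{an}}$ by $\operatorname{Gal}(\overline H/H)$. The set $Z$ is stable under this group, because $\Delta$ consists of $H$-rational points. So the images of $Z$ and $Z+\xi$ in $\mathcal A^{\mathrm{an}}$ are still disjoint, and they are compact.

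Choose $f\ge0$ in $C_c(\mathcal A^{\mathrm{an}})$ which vanishes on the first image and equals $2m^{2g}$ on the second. Then $f(R(s))=0$ and
$$T_mf(R(s))\ge m^{-2g}f(R(s)+\xi)=2.\qquad\square$$

## 3. Distribution of small parameters

We begin with a form of equidistribution on the total space. It is stated uniformly in $Q$ so that we can approach a section with real coefficients.

**Proposition 3.1.** *Let $U\subset\Gamma_{\mathbb R}$ be a compact set on which $\hat h_\eta>0$. Let $f\in C_c(\mathcal A^{\mathrm{an}})$, $m\ge1$ and $\varepsilon>0$. Then there is $\lambda>0$ with the following property. For each $Q\in U\cap\Gamma_{\mathbb Q}$ there is a proper Zariski closed subset $Y_Q\subset\mathcal A$ such that*
$$\Bigl|\int(T_mf-f)\,d\delta_x\Bigr|\le4\varepsilon+\frac2\lambda\bigl(\hat h(x)+\hat h_{\pi(x)}(Q)\bigr)$$
*for all $x\in(\mathcal A\setminus Y_Q)(\overline K)$.*

*Proof.* Extend $f$ by zero to a projective compactification of $\mathcal A$, and choose a model function $f'$ with $|f-f'|\le\varepsilon$. Let $\overline D_1,\overline D_2$ be as in (1.2.1) for $f'$, restricted to $\mathcal A$.

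For $Q\in U\cap\Gamma_{\mathbb Q}$, put
$$d_Q=\widetilde M_Q^{\,n},\qquad a_i=\overline M_Q^{\,n}\cdot\overline D_i/d_Q\quad(i=1,2).$$
By Lemma 1.1.4, $d_Q$ is bounded below by a positive constant independent of $Q$. By the same lemma, all intersection numbers formed from $\overline M_Q$, $\overline D_1$, $\overline D_2$ and $\overline N$ are polynomials in $Q$. So they are bounded on $U\cap\Gamma_{\mathbb Q}$, and so are the non-negative numbers $a_1,a_2$.

The bundles
$$\overline D_1'=\overline D_1+a_2\overline N,\qquad\overline D_2'=\overline D_2+a_1\overline N$$
are nef and satisfy $\overline M_Q^{\,n}\cdot\overline D_1'=\overline M_Q^{\,n}\cdot\overline D_2'$. For rational $\lambda\in(0,1]$, consider the nef bundle
$$\overline G=\overline M_Q+\lambda(\overline D_1'+\varepsilon\overline N).$$
Expanding in $\lambda$, we find
$$\overline G^{\,n+1}-(n+1)\,\overline G^{\,n}\cdot\lambda\overline D_2'=\overline M_Q^{\,n+1}+(n+1)\lambda\varepsilon d_Q+O(\lambda^2),$$
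with an implied constant independent of $Q$. Here $\overline M_Q^{\,n+1}\ge0$. We can therefore fix $\lambda$ so small that the left side is positive for all $Q\in U\cap\Gamma_{\mathbb Q}$, and that the same holds with the indices $1$ and $2$ exchanged.

Apply Theorem 1.1.3 in both cases. For each $Q$ we obtain a proper closed subset $Y\subset\mathcal A$ outside which
$$\Bigl|\int f'\,d\delta_x-(a_1-a_2)\Bigr|\le\varepsilon+\lambda^{-1}h_{\overline M_Q}(x).$$
Hence, for $x\notin Y$,
$$\Bigl|\int f\,d\delta_x-(a_1-a_2)\Bigr|\le2\varepsilon+\lambda^{-1}\bigl(\hat h(x)+\hat h_{\pi(x)}(Q)\bigr).\tag{3.1.1}$$

Put $Y_Q=[m]^{-1}([m]Y)$, which is again a proper closed subset. If $x\notin Y_Q$, then no translate $x+\xi$ by an $m$-torsion point lies in $Y$. All these translates have the same Néron–Tate height and the same image in $S$. So (3.1.1) holds for each of them with the same right side, and the assertion follows from Lemma 1.2.2. $\square$

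Let us call $P\in\Gamma_{\mathbb R}$ a *generating direction* if $\hat h_\eta(P)>0$ and, for every $\delta>0$, the set
$$\Gamma(P,\delta)=\{R\in\Gamma\mid\operatorname{dist}(R,\mathbb RP)\le\delta\}$$
is Zariski dense in $A$.

**Theorem 3.2.** *Let $P\in\Gamma_{\mathbb R}$ be a generating direction, and let $s_1,s_2,\dots$ be distinct points of $S(\overline K)$ with $\hat h_{s_j}(P)\to0$. Then a subsequence of $(\delta_{s_j})$ converges to a probability measure on $S^{\mathrm{an}}$. For every such limit $\mu$, the set*
$$S^{\mathrm{part}}=\{s\in S^{\mathrm{an}}\mid0<r(s)<g\}$$
*is $\mu$-negligible. In particular, if $\mathcal A$ is partially degenerate at $v$, then no such sequence exists.*

*Proof.* Since $\hat h_\eta(P)>0$, it follows from (1.1.2) that $h(s_j)$ is bounded. So Lemma 1.2.3 gives the first assertion. We pass to a subsequence with $\delta_{s_j}\to\mu$.

Each $\hat h_{s_j}^{1/2}$ is a seminorm on $\Gamma_{\mathbb R}$, and these seminorms tend to zero on $\mathbb RP$. By (1.1.1), there is a constant $c_1$ with
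$$\limsup_{j\to\infty}\hat h_{s_j}(R)\le c_1\operatorname{dist}(R,\mathbb RP)^2\qquad(R\in\Gamma_{\mathbb R}).\tag{3.2.1}$$

For $f\in C_c(\mathcal A^{\mathrm{an}})$, $m\ge1$ and $R\in\Gamma$, we set
$$I(f,m,R)=\int_{S^{\mathrm{an}}}(T_mf-f)(R(s))\,d\mu(s).$$

**Claim 3.3.** *For all $f$ and $m$, we have $\inf_{R\in\Gamma}|I(f,m,R)|=0$.*

Let $\varepsilon>0$. Take a compact neighbourhood $U$ of $P$ on which $\hat h_\eta>0$, and let $\lambda$ be given by Proposition 3.1. Choose $\delta>0$ with $4c_1\delta^2\le\lambda\varepsilon$. Then choose $Q\in U\cap\Gamma_{\mathbb Q}$ with $\|Q-P\|\le\delta$.

Since $P$ is a generating direction, there is $R\in\Gamma(P,\delta)$ with $R(S)\not\subset Y_Q$. The $s_j$ are distinct, so $R(s_j)\notin Y_Q$ for large $j$.

The function $(T_mf-f)\circ R$ belongs to $C_c(S^{\mathrm{an}})$. Also $\delta_{R(s_j)}=R_*\delta_{s_j}$, because $R$ is defined over $K$. By Proposition 3.1 and (3.2.1),
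$$|I(f,m,R)|=\lim_{j\to\infty}\Bigl|\int(T_mf-f)\,d\delta_{R(s_j)}\Bigr|\le4\varepsilon+\frac2\lambda\cdot2c_1\delta^2\le5\varepsilon .$$
This proves the claim.

**Claim 3.4.** *For all $f$ and $m$, the set*
$$\Omega(f,m)=\{s\in S^{\mathrm{an}}\mid(T_mf-f)(R(s))\ge1\ \text{for all }R\in\Gamma\}$$
*has $\mu$-measure zero.*

The set $\Omega=\Omega(f,m)$ is closed and contained in $\pi(\operatorname{supp}f)$, so it is compact. Suppose that $\mu(\Omega)>0$. By outer regularity, there is a continuous function $\chi:S^{\mathrm{an}}\to[0,1]$, equal to $1$ on $\Omega$, with
$$2\sup|f|\int_{S^{\mathrm{an}}\setminus\Omega}\chi\,d\mu\le\tfrac12\mu(\Omega).$$
Put $f_1=(\chi\circ\pi)f$. Since $T_m$ acts along the fibres,
$$T_mf_1-f_1=(\chi\circ\pi)(T_mf-f).$$
Hence $I(f_1,m,R)\ge\mu(\Omega)/2$ for every $R\in\Gamma$. This contradicts Claim 3.3, and Claim 3.4 is proved.

Now let $\mathcal F$ be a countable dense subset of $C_c(\mathcal A^{\mathrm{an}})$. For $s\in S^{\mathrm{part}}$, take $m$ and $f$ as in Corollary 2.2, and choose $f'\in\mathcal F$ with $|f-f'|\le1/2$. Then $s\in\Omega(f',m)$. Thus $S^{\mathrm{part}}$ is covered by countably many sets of measure zero.

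If $\mathcal A$ is partially degenerate at $v$, then $S^{\mathrm{part}}=S^{\mathrm{an}}$ by Lemma 1.3.1. This is impossible, since $\mu$ is a probability measure. $\square$

**Remark 3.5.** If the generating direction $P$ belongs to $\Gamma$, then $\mu$ is the canonical measure of $\overline L_P$ at $v$, by the equidistribution theorem of [YZ, §§5.4, 6.2]. So for one such section, the hypothesis of Theorem C can be weakened. It suffices that, at one finite place, $S^{\mathrm{part}}$ is not negligible for this measure.

## 4. Proof of the specialization theorem (Theorem A)

Since $A$ is non-isotrivial and geometrically simple, its $\overline K(S)/\overline K$-trace vanishes. By the Lang–Néron theorem (see [Co]), the group $\Gamma=A(\overline K(S))$ is finitely generated, and $\hat h_\eta$ is positive definite on $\Gamma_{\mathbb R}$. After a finite extension of $K$, we have $\Gamma=\mathcal A(S)$. We take $\|\cdot\|=\hat h_\eta^{1/2}$, and we may assume $\Gamma_{\mathbb R}\ne0$.

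**Claim 4.1.** *Every non-zero $P\in\Gamma_{\mathbb R}$ is a generating direction.*

By Dirichlet's theorem on simultaneous approximation, each set $\Gamma(P,\delta)$ is infinite. By Faltings' theorem on finitely generated subgroups in characteristic zero [Fa], its Zariski closure is a finite union of translates of abelian subvarieties. One of them has positive dimension. As $A$ is geometrically simple, it equals $A$. This proves the claim.

Suppose that Theorem A fails. Then there are distinct points $s_j\in S(\overline K)$ and vectors $P_j\in\Gamma_{\mathbb R}$ with $\|P_j\|=1$ and
$$\frac{\hat h_{s_j}(P_j)}{1+h(s_j)}\longrightarrow0 .$$
The convergence in (1.1.2) is uniform on the unit sphere. Hence $h(s_j)$ is bounded, and $\hat h_{s_j}(P_j)\to0$.

Passing to a subsequence, we may assume that $P_j$ tends to a unit vector $P$. By (1.1.1),
$$\hat h_{s_j}(P)^{1/2}\le\hat h_{s_j}(P_j)^{1/2}+\bigl(c_0(1+h(s_j))\bigr)^{1/2}\|P-P_j\|\longrightarrow0 .$$
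In view of Claim 4.1, this contradicts Theorem 3.2. $\square$

### 4.2. Proof of Corollary B

For $s\notin\Sigma$, the form $\hat h_s-c\,\hat h_\eta$ is positive semidefinite. Therefore
$$\operatorname{Reg}_s(\Lambda)\ge c^{\operatorname{rk}\Lambda}\operatorname{Reg}_\eta(\Lambda)>0,$$
where $\operatorname{Reg}_\eta(\Lambda)$ is the discriminant of $\hat h_\eta$ on $\Lambda$.

Now let $P\in\mathcal A(S)$ be non-torsion. By Theorem A, the essential minimum of $h_{\overline L_P}$ is at least $c\,\hat h_\eta(P)$.

Since $\overline L_P$ is nef, there are nef Hermitian $\mathbb Q$-line bundles $\overline{\mathcal L}_i$ on projective models of $S$ whose heights are at least $h_{\overline L_P}$, and whose degrees and self-intersections tend to those of $\overline L_P$. Indeed, take the nef models provided by the definition of nefness, and add small multiples of a fixed nef model bundle to absorb the error along the boundary.

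Zhang's inequality [Zh2, Theorem 1.10] gives
$$\widehat{\deg}(\overline{\mathcal L}_i^{\,2})\ge c\,\hat h_\eta(P)\deg(\mathcal L_{i,K}).$$
Letting $i\to\infty$, we obtain the second assertion. $\square$

### 4.3. Proof of Theorem C

We may assume that $P$ is defined over $K$. If $\hat h_\eta(P)>0$, then $P$ is a generating direction for $\Gamma=\mathbb ZP$, and Theorem 3.2 applies.

If $\hat h_\eta(P)=0$, then a positive multiple $kP$ comes from a point $b\in A_0(\overline K)$, where $A_0$ is the trace of $A$ [Co]. The point $b$ is not torsion. The pull-back of $L$ to $A_0\times\{s\}$ is symmetric and ample, and its numerical class does not depend on $s$. So $\hat h_s(kP)$ is a positive constant. $\square$

### 4.4. Proof of Corollary D

The geometric monodromy of a Lefschetz pencil of plane curves is Zariski dense in the symplectic group, by the theorem of Kazhdan and Margulis [De1, 5.10]. The same holds for its subgroups of finite index. Hence the generic Jacobian is non-isotrivial and geometrically simple. We show that the family is partially degenerate at $3$.

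Over $\overline{\mathbb F}_3$, the quartic $E=0$ is an Edwards curve. It is irreducible of geometric genus one, and its singular points are the two ordinary nodes $(1:0:0)$ and $(0:1:0)$.

Consider a smooth member $aF+bG=0$ over a finite extension of $\mathbb Q_3$, with $\max(|a|,|b|)=1$. Its equation defines a flat model with special fibre
$$E\cdot(\bar a\,x^{d-4}+\bar b\,y^{d-4})=0 .$$
The second factor takes the values $\bar a$ and $\bar b$ at the two nodes, so it is non-zero at one of them. Near that node the special fibre coincides with the quartic, and the model is semistable.

After a finite extension, the model admits a semistable modification which is an isomorphism over its semistable locus [Te, §1]. The special fibre of the modification has a component of geometric genus one with a node. Thus its dual graph contains a loop, and its generalized Jacobian has both a non-zero toric part and a non-zero abelian part. This is the required partial degeneration.

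Finally, the pairs $(F,G)$ which span a Lefschetz pencil form a dense Zariski open set. So the pairs in the statement have density $3^{-(d+1)(d+2)}$ among all integral pairs, ordered by the size of their coefficients. $\square$
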